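\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}

\title{The Optimal Trade-off Between Memory and Matrix-Vector Products
for General Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matrix-free solvers access a linear system $Ax=b$ of order $n$ only through
matrix-vector products. If the Krylov space of $b$ has dimension $k$, then
GMRES finds $x$ with $k$ products, but it stores $k$ vectors. For symmetric
positive definite matrices, conjugate gradients achieves the same count with a
fixed number of vectors. For general matrices, the Faber--Manteuffel theorem
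excludes such a method only among recurrences of a prescribed form. We settle
the question for all adaptive, nonlinear and randomized algorithms in exact real
arithmetic. With storage for $s$ vectors, the optimal number of products is
$k+\Theta(k/s)$. This holds for transpose-free solvers for all $k\le n$, and
for solvers that also use $A^\top$ when $k\le n/3$. For generic matrices, a
transpose-free solver needs at least $n-1+n/(2s+7)$ products. The termination
bound $n+n/s$ of IDR($s$) is therefore optimal up to the constant in its second
term, and termination in $n$ steps requires storing $(n^2-7n)/2$ numbers. We
also prove a finite-precision version for Gaussian systems, in which memory is
counted in bits and the solver is otherwise arbitrary.
\end{abstract}

\section{Introduction}\label{sec:intro}

Krylov subspace methods are the standard tools for linear systems $Ax=b$ whose
matrix is available only through products with vectors
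\citep[e.g.,][]{greenbaum}. Their cost is governed by two resources: the number
of products, and the amount of data kept from one product to the next. For
symmetric positive definite $A$ the two are not in conflict. The conjugate
gradient method \citep[CG;][]{hs} keeps a fixed number of vectors and terminates
after $k\le n$ products, where $k$ is the dimension of the Krylov space of $b$.
For general $A$, GMRES \citep{ss} also terminates after $k$ products, but it
keeps a basis of the whole space.

In 1981 Golub asked whether CG has a counterpart for nonsymmetric matrices
\citep[see][for the history]{ls}. \citet{fm} answered this for methods that
generate an orthogonal Krylov basis by a single short recurrence. Apart from
trivial cases, such a recurrence exists only if the adjoint of $A$ is a
polynomial of low degree in $A$. Their theorem restricts the form of a method,
however, and does not bound its memory. Multiple recursions already handle
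matrices that the theorem excludes \citep{bm}, and a solver need not build an
orthogonal basis at all \citep[see][chapter 6]{greenbaum}.

Indeed, methods that give up orthogonality come close to the GMRES count. For
generic matrices, where $k=n$, Bi-CGSTAB \citep{vdv} terminates after about $2n$
products. IDR($s$) keeps $O(s)$ vectors and generically terminates after at most
$n+n/s$ products \citep[][see also \citealp{yc}]{sg}. Block Wiedemann methods
offer a related trade-off in exact linear algebra \citep{coppersmith,kaltofen}.
It has remained unclear whether any of this overhead is necessary. The known
lower bounds for matrix-vector algorithms allow unlimited memory, so none of them
can exceed $n$ \citep[e.g.,][]{nemirovsky,bhsw,dem,dmmm}. Lower bounds that do
account for memory are available for regression from random samples and for
nonsmooth convex optimization \citep[e.g.,][]{ssv,mssv,mns}, but they concern
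different oracles. To our knowledge, no published result rules out a solver for
general matrices that stores $O(n)$ numbers and always terminates as early as
GMRES.

Here we determine the overhead up to a constant factor. Let $T^*$ be the least
number of products with which an algorithm that stores $sn$ real numbers can
solve systems whose Krylov space has dimension $k$. For every integer $s\ge5$ we
prove
\begin{equation}\label{eq:main}
 k-1+\frac{k}{40s+110}\;\le\;T^*\;\le\;k+\frac{4k}{s-4}.
\end{equation}
The upper bound does not use $A^\top$. The lower bound holds for transpose-free
solvers for every $k\le n$, and for solvers with access to $A^\top$ when
$k\le n/3$. The solver may be nonlinear and randomized, may leave the Krylov
space, and may store any algebraic encoding of its history. It need only succeed
on a set of positive measure.

The proof stops the solver shortly before its last necessary product. A rank-one
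secant update then changes the solution without changing any product seen so far.
The same stored data must therefore suffice to finish many different systems, and
this forces the data to have large dimension.

Section \ref{sec:background} defines the model. Section \ref{sec:method} develops
the continuation argument, and section \ref{sec:performance} uses it to prove
(\ref{eq:main}) and a sharper bound for $k=n$. Section \ref{sec:examples} applies
the results to familiar classes of methods, and section \ref{sec:discussion}
discusses their limits. Appendix \ref{app:bits} treats finite precision.

\section{Limited-Memory Solvers}\label{sec:background}

Fix $n$ and a nonzero $b\in\R^n$. An \emph{$(M,T)$-solver} has a state
$w_t\in\R^M$, with $w_0$ independent of $A$. For $t=1,\dots,T$ it computes
\begin{equation}\label{eq:model}
 z_t=Q_t(w_{t-1}),\qquad a_t=Az_t\ \text{ or }\ a_t=A^\top z_t,\qquad
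 w_t=U_t(w_{t-1},a_t),
\end{equation}
and finally it returns $X(w_T)$. We call $z_t$ a \emph{forward} or a
\emph{transposed} query, and $a_t$ its answer. The type of a query may depend on
$w_{t-1}$. A solver is \emph{transpose-free} if all its queries are forward. The
state may also carry a label from any finite set, at no charge. A solver that
stops early is padded with zero queries. We write $s=M/n$ for the memory measured
in vectors.

All maps involved are required to be semialgebraic. They may depend on $t$, $n$,
$k$, $b$ and on arbitrary real constants. This covers arithmetic, roots,
comparisons, pivoting, and exact eigenvalue or singular value decompositions,
with no limit on the work or scratch space used between two products. Some
restriction is unavoidable, since an arbitrary map could interleave the digits of
many real numbers. A \emph{randomized} solver is a measurable family of such
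solvers, indexed by a seed that is independent of $A$. Storing the seed is free.

\subsection{Generic Systems of a Given Grade}\label{sec:generic}

Write $v_l=A^lb$ and $K=\spn(v_0,v_1,\dots)$. The \emph{grade} of the system is
$\dim K$, and $\G_k$ denotes the set of nonsingular matrices for which it equals
$k$. For $A\in\G_k$, the vectors $v_0,\dots,v_{k-1}$ form a basis of $K$, and
$x=A^{-1}b$ lies in $K$.

Complete this basis with $n-k$ coordinate vectors. Then $A$ is specified by
$v_1,\dots,v_{k-1}$, by the $k$ coefficients of $v_k$ in the basis of $K$, and by
the images of those coordinate vectors. These
\[
 n(k-1)+k+n(n-k)=n^2-n+k
\]
parameters range over an open set, and the correspondence is rational in both
directions. Finitely many such charts cover $\G_k$, and they define its sets of
positive measure. Almost every matrix belongs to $\G_n$.

We say that a solver \emph{solves grade $k$} if it returns exactly $A^{-1}b$ on a
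set of pairs (seed, $A\in\G_k$) of positive measure. By Fubini's theorem we may
then fix the seed. The success set is now semialgebraic and has positive measure,
so it contains a nonempty relatively open set $\Omega\subset\G_k$.

Let $F$ be the countable field generated by the entries of $b$ and the constants
of the solver. For a finite tuple $\alpha$ of real numbers, let $\td(\alpha)$ be
the transcendence degree of $F(\alpha)$ over $F$. We call $A\in\G_k$
\emph{generic} if its chart parameters are algebraically independent over $F$, so
that
\begin{equation}\label{eq:tdA}
 \td(A)=n^2-(n-k).
\end{equation}
Almost every point of $\Omega$ is generic.

We use two standard facts. First, transcendence degree is additive in towers of
fields. Second, if $f$ is a semialgebraic map defined over $F$, then the entries
of $f(\alpha)$ are algebraic over $F(\alpha)$. The latter follows from quantifier
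elimination \citep[see][]{bcr}: a single point described by sign conditions on
univariate polynomials must be a root of one of the nonzero ones.

\section{The Secant Continuation Argument}\label{sec:method}

We first show that any foreknowledge of a product has to be paid for with stored
numbers (section \ref{sec:predict}). We then extract such foreknowledge from the
state of a solver (section \ref{sec:continue}).

\subsection{Predicted Products}\label{sec:predict}

Let $\alpha$ be a finite tuple of reals, called the \emph{advice}. It may depend
on $A$ in any way. Consider forward or transposed queries $z_1,\dots,z_J$ to $A$,
with answers $a_1,\dots,a_J$. Let $F_j$ be the field of real numbers algebraic
over $F(\alpha,a_1,\dots,a_j)$. The sequence is \emph{admissible} if
$z_j\in F_{j-1}^n$ for all $j$. For example, the queries of a solver, followed by
its output as one more forward query, are admissible with empty advice.

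Let $V_j$ and $Z_j$ be the spans of the forward and the transposed queries among
the first $j$. A forward query $z_j$ is \emph{new} if $z_j\notin V_{j-1}$, and
\emph{old} otherwise. Step $j$ is \emph{predicted} by a subspace $W_j$ if $z_j$
is a new forward query, $a_j\in W_j$, and $W_j$ is spanned by vectors in
$F_{j-1}^n$. The \emph{saving} of this step is
\[
 \sigma_j=n-\dim Z_j-\dim W_j.
\]

\begin{lemma}\label{lem:saving}
Let $A\in\G_k$ be generic. For any admissible sequence and any set $P$ of its
predicted steps,
\[
 \sum_{j\in P}\sigma_j\le\td(\alpha)+n-k.
\]
\end{lemma}

\begin{proof}
Put $\mu_j=(n-\dim V_j)(n-\dim Z_j)$, so that $\mu_0=n^2$. Let $\tau_j$ be the
transcendence degree of $F_j$ over $F_{j-1}$. We claim that
$\tau_j\le\mu_{j-1}-\mu_j$.

An old forward query is a combination of earlier forward queries with
coefficients in $F_{j-1}$, so $\tau_j=0$. For a new forward query, the answer
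satisfies $z^\top a_j=(A^\top z)^\top z_j$ for every earlier transposed query
$z$. It therefore lies in an affine space defined over $F_{j-1}$, of dimension
$n-\dim Z_j=\mu_{j-1}-\mu_j$. Transposed queries are symmetric, which proves the
claim. For $j\in P$ we use instead
\[
 \tau_j\le\dim W_j=\mu_{j-1}-\mu_j-\sigma_j.
\]
Finally, the matrices consistent with all answers form an affine space of
dimension $\mu_J$ defined over $F_J$. Hence
\[
 \td(A)\le\td(\alpha)+\sum_{j=1}^J\tau_j+\mu_J
 \le\td(\alpha)+n^2-\sum_{j\in P}\sigma_j,
\]
and (\ref{eq:tdA}) gives the result.
\end{proof}

\begin{remark}
Lemma \ref{lem:saving} is a linear-algebraic form of the compression argument
that \citet{yao} used for inverting permutations with advice. Charging memory for
predicted oracle answers is also the basis of memory-hardness proofs in
cryptography \citep[e.g.,][]{scrypt}. Transcendence degree is a classical
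substitute for description length in algebraic complexity
\citep[see][]{bcs,mp}.
\end{remark}

Predicted steps can be located by comparing dimensions.

\begin{lemma}\label{lem:count}
Let $A$ be nonsingular, and let $Y$ be spanned by vectors in $F_0^n$. Among the
first $J$ steps of an admissible sequence, exactly $\dim(Y\cap AV_J)$ are
predicted by $W_j=Y+AV_{j-1}$.
\end{lemma}

\begin{proof}
There are $\dim V_J$ new forward queries. Each is either predicted by
$Y+AV_{j-1}$ or raises the dimension of this space by one. No other step changes
the space. The number predicted is therefore
$\dim V_J+\dim Y-\dim(Y+AV_J)=\dim(Y\cap AV_J)$.
\end{proof}

As a first consequence, a solver cannot reach the solution early.

\begin{lemma}\label{lem:early}
Let $A\in\G_k$ be generic. Consider an admissible sequence with empty advice and
$x\in V_J$, and put $N=\dim V_J+\dim Z_J$. Then $N\ge k$. If moreover $N<n/2$,
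then $\dim V_J\ge k$.
\end{lemma}

\begin{proof}
Since $b\in AV_J$, Lemma \ref{lem:count} with $Y=\spn(b)$ gives a step predicted
by a subspace of $AV_J$. Its saving is at least $n-N$, so Lemma \ref{lem:saving}
gives $N\ge k$.

Now suppose $\dim V_J<k$. Append the forward queries $v_0,\dots,v_{k-1}$. This is
admissible, because $v_0=b$ and each later query is the preceding answer. At
least one of them is new. Let $j$ be the last such step. Then $K\subset V_j$, and
$a_j\in K$, so step $j$ is predicted by $V_j$. Its saving is at least $n-N-k$.
Lemma \ref{lem:saving} applied to both steps gives $(n-N)+(n-N-k)\le n-k$, that
is, $N\ge n/2$.
\end{proof}

\subsection{Continuing a Solver on Secant Updates of the Matrix}
\label{sec:continue}

Fix an $(M,T)$-solver that is correct on $\Omega$, and a generic $A\in\Omega$.
Stop the solver after $t_0$ products, in state $w$. Let $V$ and $Z$ be the spans
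of its forward and transposed queries so far, and let $d=T-t_0$. Suppose that
$x\notin V$, and choose $q\perp V$ with $q^\top x\ne0$. For a nonzero
$y\in K\cap Z^\perp$, consider
\begin{equation}\label{eq:secant}
 A_y=A+yq^\top .
\end{equation}
This update preserves every secant equation observed so far: $A_y=A$ on $V$, and
$A_y^\top=A^\top$ on $Z$. The solver therefore reaches the same state $w$ on
$A_y$. Updates with this hereditary property go back to \citet{barnes} and
\citet{gs}. Matrices with identical query transcripts also underlie the
non-identifiability results of \citet{hht}.

The space $K$ is invariant under $A_y$. If $y$ is short enough, then $A_y$ is
nonsingular and $b,A_yb,\dots,A_y^{k-1}b$ are still independent. Thus
$A_y\in\G_k$, and in fact $A_y\in\Omega$. We always scale $y$ by a small rational
number so that this holds. The solver then returns $x_y=A_y^{-1}b$, and
\begin{equation}\label{eq:xy}
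 Ax_y=b-(q^\top x_y)\,y,\qquad q^\top x_y\ne0 .
\end{equation}
To see the second assertion, note that $q^\top x_y=0$ would give $x_y=x$ and
hence $q^\top x=0$. In particular $x_y\ne x$, so the output cannot be a function
of $w$ alone. This shows that
\begin{equation}\label{eq:dpos}
 K\cap Z^\perp\ne\{0\}\quad\Longrightarrow\quad d\ge1 .
\end{equation}

\begin{lemma}\label{lem:continue}
Let $y_1,\dots,y_m\in K\cap Z^\perp$ be scaled as above, with $b,y_1,\dots,y_m$
linearly independent. There is a sequence of queries to $A$, admissible with
advice $(w,q,y_1,\dots,y_m)$, for which $\dim V_J+\dim Z_J\le md+1$. It has $m$
distinct predicted steps, the $i$th of which saves at least $n-id-2$.
\end{lemma}

\begin{proof}
For $i=1,\dots,m$, run the last $d$ steps of the solver on $A_{y_i}$, starting
each time from $w$. Then submit the output $x_{y_i}$ as a forward query. Since
\[
 A_{y_i}z=Az+y_i(q^\top z),\qquad A_{y_i}^\top z=A^\top z+q(y_i^\top z),
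\]
each step needs one query to $A$, and the resulting sequence is admissible.

Each run makes $d+1$ queries. The first depends only on $w$, so it is the same in
all runs. If run $i$ ends at step $J_i$, then
$\dim V_{J_i}+\dim Z_{J_i}\le id+1$.

Put $Y_i=\spn(b,y_1,\dots,y_i)$. By (\ref{eq:xy}), the vectors
$Ax_{y_1},\dots,Ax_{y_i}$ are independent and lie in $Y_i\cap AV_{J_i}$. It
follows that $\dim(Y_i+AV_{J_i})\le\dim V_{J_i}+1$. By Lemma \ref{lem:count}, at
least $i$ steps $j\le J_i$ are predicted by $Y_i+AV_{j-1}$, and each of them saves
at least $n-id-2$. For $i=1,\dots,m$ in turn, choose one such step that has not
been chosen before.
\end{proof}

\section{Performance of Limited-Memory Solvers}\label{sec:performance}

Lemma \ref{lem:continue} does not yet bound the memory. Each run saves about $n$
numbers, but its vector $y_i$ adds $n$ numbers to the advice. We resolve this by
placing the $y_i$ far apart along the Krylov sequence. About half of them then
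predict a second product.

\begin{theorem}\label{thm:grade}
Let an $(M,T)$-solver, possibly randomized, solve grade $k$, where $1\le k\le n$.
Suppose that it is transpose-free or that $k\le n/3$. Then, with $s=M/n$,
\[
 T\ge k-1+\frac{k}{40s+110}.
\]
\end{theorem}

\begin{proof}
If $k\le n/3$ and $T+1\ge n/2$, then $T\ge k-1+k/2$ and we are done. We may
therefore assume that the solver is transpose-free or that $T+1<n/2$. Fix the
seed, $\Omega$, and a generic $A\in\Omega$. Consider the solver's queries followed
by its output. In either case, Lemma \ref{lem:early} shows that along this
sequence
\begin{equation}\label{eq:needk}
 x\in V_j\quad\Longrightarrow\quad\dim V_j\ge k .
\end{equation}

\emph{Stopping the solver.}
The output is $x$, so by (\ref{eq:needk}) the solver makes at least $k-1$ forward
products. Stop it as soon as it has made $k-1$. By (\ref{eq:needk}) again,
$x\notin V$. Let $\rho$ be the number of transposed products made so far, and put
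\[
 D=T-k+1=\rho+d .
\]
We have $D\ge1$, since $\rho=0$ implies $d\ge1$ by (\ref{eq:dpos}). Let
$m=\lfloor k/(10D)\rfloor$ and $L=2D$. If $m=0$, then $D>k/10$ and the claim
holds. Assume $m\ge1$, so that $k\ge10$ and $mL\le k/5\le k-1$.

\emph{Choosing the updates.}
Since $\dim Z\le\rho$, for each $i=1,\dots,m$ there is a nonzero
\[
 y_i\in\spn(v_{iL-\rho},\dots,v_{iL})\cap Z^\perp .
\]
These index windows are disjoint and avoid $0$, because $\rho<L$. Hence
$b,y_1,\dots,y_m$ are independent. Let $\ell_i\in[iL-\rho,\,iL]$ be the largest
index that occurs in $y_i$ with a nonzero coefficient. Lemma \ref{lem:continue}
provides an admissible sequence with $m$ predicted steps, each saving at least
$n-mD-2$.

\emph{Finding further predicted steps.}
Append the forward queries $v_0,v_1,\dots,v_{mL-1}$. They are independent, and the
earlier forward queries span at most $md+1$ dimensions. Thus at most $md+1$ of the
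appended queries are old. Let segment $i$ consist of the queries $v_l$ with
$(i-1)L\le l<\ell_i$. The segments are disjoint, and each has at least
$L-\rho=D+d$ members. The number of segments that contain only old queries is
therefore at most
\[
 \frac{md+1}{D+d}\le\frac{m+1}{2}.
\]
Here we used $D+d\ge2d$ if $d\ge1$, and $D,m\ge1$ if $d=0$.

So at least $(m-1)/2$ segments contain a new query. In such a segment $i$, let
$v_l$ be the last new query, made at step $j$. Its answer is $v_{l+1}$. If
$l+1<\ell_i$, then $v_{l+1}$ is the next query and is old, so $v_{l+1}\in V_j$. If
$l+1=\ell_i$, then $v_{l+1}\in\spn(y_i,v_0,\dots,v_l)$. In both cases step $j$ is
predicted by $V_j+\spn(y_i)$. Its saving is at least
\[
 n-(md+1)-mL-1\ge n-3mD-2>0 .
\]

\emph{Counting.}
The advice has transcendence degree at most $M+n+mn$. Lemma \ref{lem:saving} gives
\[
 m(n-mD-2)+\frac{m-1}{2}\,(n-3mD-2)\le M+mn+2n-k,
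\]
and therefore
\[
 M\ge\frac m2\,(n-5mD)-3m+k-\frac{5n}{2}\ge\frac{mn}{4}-\frac{5n}{2}.
\]
The last step uses $5mD\le n/2$ and $3m\le k$. Since $m>k/(10D)-1$, we obtain
$s\ge k/(40D)-11/4$, which is the claim.
\end{proof}

\begin{remark}
The theorem applies to every nonempty relatively open subset of $\G_k$. It
therefore holds even if the solver is promised that $A$ is arbitrarily close to
the identity. Symmetric matrices escape the argument because the updates
(\ref{eq:secant}) do not in general preserve symmetry.
\end{remark}

When $k=n$, the space $K$ is all of $\R^n$. We can then choose updates that are
cheap to describe, and obtain a better constant.

\begin{theorem}\label{thm:full}
Let an $(M,T)$-solver, possibly randomized, solve grade $n$. Suppose that at most
$n-r$ of its first $n-1$ products are transposed, where $1\le r\le n$. Then
\[
 T\ge n-1+\frac{r^2}{2M+7n}.
\]
In particular, every transpose-free solver of grade $n$ has
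$T\ge n-1+n/(2s+7)$.
\end{theorem}

\begin{proof}
By padding we may assume $T\ge n-1$. Fix the seed and a generic $A\in\Omega$, and
stop the solver at $t_0=n-1$. Lemma \ref{lem:early} gives $x\notin V$. Since
$\dim Z^\perp\ge r$, we have $d\ge1$ by (\ref{eq:dpos}). This settles $r\le2$, so
assume $r\ge3$ and let $m=\lfloor(r-2)/d\rfloor$.

Take a basis of $Z^\perp$ in reduced echelon form. Each basis vector has at least
$r$ entries equal to $0$ or $1$. After we discard at most one of them, they are
independent together with $b$. Let $y_1,\dots,y_m$ be small rational multiples of
$m$ of the remaining vectors. Then $\td(y_i)\le n-r$, and Lemmas \ref{lem:saving}
and \ref{lem:continue} give
\[
 \sum_{i=1}^m(n-id-2)\le M+n+m(n-r).
\]
Write $r-2=md+e$ with $0\le e<d$. Then
\[
 M+n\ge\frac{dm(m-1)}2+me\ge\frac{(r-2)^2}{2d}-\frac{r-2}{2}
 \ge\frac{r^2}{2d}-\frac{5n}{2}.
\]
Hence $d\ge r^2/(2M+7n)$.
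\end{proof}

\subsection{A Matching Upper Bound}

\begin{theorem}\label{thm:upper}
For integers $1\le p\le k\le n$, there is a randomized transpose-free solver with
$M\le(2p+3)n$ and $T=k+2(\lceil k/p\rceil-1)$ that returns $A^{-1}b$ with
probability one for every $A\in\G_k$.
\end{theorem}

\begin{proof}
Let $L=\lceil k/p\rceil$, and let the seed be a Gaussian matrix
$R\in\R^{n\times p}$. Compute $v_1,\dots,v_{k+L-1}$ in order. Keep the current
vector, all sketches $R^\top v_l$, and the at most $p$ checkpoints $v_{iL}$ with
$iL<k$. This takes at most $n+p(k+L)+pn\le(2p+3)n$ numbers.

We claim that $\Phi(z)=(R^\top A^hz)_{0\le h<L}$ is almost surely injective on
$K$. Injectivity is the nonvanishing of a polynomial in $R$, so it suffices to
exhibit one such $R$. Choose $\varphi$ with $\varphi^\top v_l=0$ for $l<k-1$ and
$\varphi^\top v_{k-1}=1$. The matrix $(\varphi^\top A^hv_l)_{0\le h,l<k}$ is
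anti-triangular with unit anti-diagonal. Thus the functionals $\varphi^\top A^h$,
$h<k$, separate the points of $K$. If $R$ has the columns $(A^\top)^{iL}\varphi$,
$0\le i<p$, then $\Phi$ includes all of these functionals. This proves the claim.

The sketches contain $\Phi(v_0),\dots,\Phi(v_k)$. They therefore determine the
coefficients in $v_k=\sum_{l<k}c_lv_l$. As $A$ is nonsingular, $c_0\ne0$, and
\[
 x=\frac1{c_0}\Big(v_{k-1}-\sum_{l=1}^{k-1}c_lv_{l-1}\Big)
  =:\sum_{l<k}\xi_lv_l
  =\sum_{h<L}A^h\sum_{i:\,iL+h<k}\xi_{iL+h}\,v_{iL}.
\]
Horner's rule evaluates the last expression from the checkpoints with $L-1$
further products.
\end{proof}

\begin{remark}
This construction combines known ideas. Recovering the minimal polynomial from
projections is due to \citet{wiedemann} and, in block form, \citet{coppersmith}.
The evaluation scheme is of the type introduced by \citet{ps}, and \citet{ng} used
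such checkpoints to represent Krylov bases. Taking
$p=\min(k,\lfloor(s-3)/2\rfloor)$ gives the upper bound in (\ref{eq:main}). In
particular, $T^*-k=\Theta(k/s)$ uniformly for $5\le s\le k/124$.
\end{remark}

The results so far concern exact termination. Theorem \ref{thm:bits} in Appendix
\ref{app:bits} shows that an overhead of order $n/s$ is still necessary when the
products are noisy, the state consists of bits, and the residual only has to be
polynomially small in $n$.

\section{Examples}\label{sec:examples}

\subsection{Short Recurrences That Follow GMRES}

Suppose that a solver makes $k+\delta$ products with $A$ or $A^\top$, where
$\delta\ge0$ and $k\le n/3$. Suppose also that for every nonsingular $A$ its output
$\hat x$ satisfies, with positive probability,
\[
 \|b-A\hat x\|\le C\min_{z\in\spn(v_0,\dots,v_{k-1})}\|b-Az\| .
\]
The norm and the finite factor $C$ may both depend on $A$. On $\G_k$ the minimum
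is zero, so Theorem \ref{thm:grade} gives
\[
 s\ge\frac{k}{40(\delta+1)}-\frac{11}{4}.
\]
Matching GMRES without delay thus requires $\Omega(k)$ vectors, and a fixed number
of vectors forces a delay of $\Omega(k)$ products. This answers Golub's question in
the negative for general matrices, whatever the form of the recurrence.

\subsection{IDR($s$) and Limited-Memory Secant Methods}

IDR($s$) is transpose-free and keeps $O(s)$ vectors. By Theorem \ref{thm:full},
every transpose-free solver with that much storage needs $n-1+\Omega(n/s)$ products
for almost every matrix. Termination after $n$ products requires
$M\ge(n^2-7n)/2$, which is about half the storage of the matrix itself.

The same conclusion applies to nonlinear solvers when they are run on the map
$z\mapsto Az-b$. This includes limited-memory Broyden updates, multisecant updates
and windowed Anderson acceleration. No semialgebraic rule for selecting, merging or
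compressing $s$ secant pairs can give generic termination in fewer than
$n-1+\Omega(n/s)$ evaluations.

\subsection{Methods That Alternate Between $A$ and $A^\top$}

BiCG and CG on the normal equations use the two kinds of product in turn. Theorem
\ref{thm:full} with $r=\lceil n/2\rceil$ covers every solver that alternates in
this way, and gives $T\ge n-1+n/(8s+28)$. Such access to the transpose can
therefore improve on the overhead of IDR($s$) by at most a constant factor.

\section{Discussion}\label{sec:discussion}

For general linear systems, the memory in vectors times the number of products
beyond the GMRES count must be of order $k$, and this can be attained. The
conflict between short recurrences and early termination is thus a property of the
problem. It does not depend on orthogonality, on linearity of the updates, or on
staying inside the Krylov space.

Three limitations should be noted. First, the constants in (\ref{eq:main}) do not
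match, and we have not tried to optimize them. Second, for $k>n/3$ we treat
transposed products only in the setting of Theorem \ref{thm:full}. We do not know
whether a solver that spends almost all of its products on $A^\top$ can do better
there. Third, Theorem \ref{thm:upper} is a statement about exact arithmetic and
makes no claim of numerical stability. The finite-precision bound below might
therefore admit improvement. Its extension to approximate solutions with $k\ll n$
is also left open.

\newpage
\appendix
\section*{Supplementary Materials}

\section{The Lower Bound in Finite Precision}\label{app:bits}

This appendix removes the algebraic restriction on the solver. We keep the
transpose-free form of (\ref{eq:model}), but the state now consists of $B$ bits in
total, and the maps are arbitrary measurable functions. The seed is still free.
Queries satisfy $\|z_t\|\le1$, and the answers are $Az_t+\eta\zeta_t$, where the
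$\zeta_t\sim N(0,I)$ are independent and model rounding errors. Norms are
Euclidean, and logarithms are to base two.

\begin{theorem}\label{thm:bits}
Let $n\ge40000$, $\|b\|=1$ and $0<\eta\le\varepsilon\le1/n$, and let $A$ have
independent $N(0,1)$ entries. Suppose that a solver with $B$ bits makes at most
$n-1+d$ products, where $d\ge1$, and returns $\hat x$ with
$\|A\hat x-b\|\le\varepsilon$ with probability at least $1/2$. Then
\[
 B\ge\frac{n^2}{64d}\log\frac1\varepsilon-9n\log\frac1\eta .
\]
\end{theorem}

\begin{proof}
For $d>n/16$ the right-hand side is negative, so assume $d\le n/16$. Fix a seed
with success probability at least $1/2$, and pad the solver to $n-1+d$ products.

We use the following standard fact twice. Suppose that at most $n$ queries are
chosen adaptively from the earlier exact products and from randomness independent
of $A$. Orthonormalize them in order, choosing a further orthogonal direction
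whenever a query is dependent or none is left. This gives an orthonormal basis
$q_1,\dots,q_n$ with the $j$th query in $\spn(q_1,\dots,q_j)$. Then
$Aq_1,\dots,Aq_n$ are independent $N(0,I)$ vectors, and they are independent of the
auxiliary randomness. Indeed, given that randomness and $Aq_1,\dots,Aq_{j-1}$, the
vector $q_j$ is determined, and by induction $A$ is still standard Gaussian on the
orthogonal complement of $q_1,\dots,q_{j-1}$.

\emph{Resampling the last direction.}
Apply this fact to the first $n-1$ queries. Let $w$ be the state after them, and
put $q=q_n$ and $h=Aq$. Let $\mathcal F$ be the $\sigma$-field generated by
$Aq_1,\dots,Aq_{n-1}$ and $\zeta_1,\dots,\zeta_{n-1}$. Then $w$, $q$ and
$A-hq^\top$ are $\mathcal F$-measurable, while $h\sim N(0,I)$ is independent of
$\mathcal F$.

Let $m=\lfloor n/(8d)\rfloor\ge n/(16d)$. Draw fresh independent vectors
$g_1,\dots,g_m\sim N(0,I)$, and define
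\[
 A_i=A+(g_i-h)q^\top .
\]
The pair $(w,A_i)$ has the same law as $(w,A)$. Continuing the solver from $w$ on
$A_i$, with fresh noise, therefore gives an output $\hat x_i$ such that
$\|A_i\hat x_i-b\|\le\varepsilon$ with probability at least $1/2$.

Let $\nu$ be a unit normal to $Aq_1,\dots,Aq_{n-1}$. Up to sign it is uniform on
the sphere, and it is independent of $g_i$. A coordinate of a uniform unit vector
has density at most $\sqrt n/2$. Hence each of the events
\[
 |\nu^\top b|\ge\frac1{20\sqrt n},\qquad|\nu^\top g_i|\le2
\]
fails with probability at most $1/20$. Suppose that both hold and that the run
succeeds. With $\theta=q^\top\hat x_i$ we have
$\nu^\top A_i\hat x_i=\theta\,\nu^\top g_i$. Since
$\varepsilon\le1/(40\sqrt n)$, it follows that $|\theta|\ge1/(80\sqrt n)$. Also
$\|\theta(g_i-h)-(b-A\hat x_i)\|\le\varepsilon$. Thus, with probability at least
$2/5$,
\begin{equation}\label{eq:close}
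 \dist\big(g_i-h,\ \spn(b,A\hat x_i)\big)\le80\,\varepsilon\sqrt n .
\end{equation}

\emph{Rounding the advice.}
Round the entries of $q$ and $h$ to the nearest multiples of $\gamma=\eta/n^2$.
The results $\tilde q$ and $\tilde h$ have errors of norm at most
$\gamma\sqrt n/2$. Let $\tilde x_i$ be the output of the solver continued from $w$,
with fresh noise, on
\[
 \tilde A_i=A+(g_i-\tilde h)\tilde q^\top .
\]
By Chebyshev's inequality, $\|h\|$ and $\|g_i\|$ are both at most $2\sqrt n$
except with probability at most $1/50$. When they are,
$\|\tilde A_i-A_i\|\le2\gamma n+\gamma\sqrt n\le3\eta/n$.

Two Gaussians with covariance $\eta^2I$ whose means differ by at most $3\eta/n$
have total variation distance at most $3/(2n)$. Condition on $\mathcal F$, $h$ and
$g_i$, and couple the two runs step by step. Their outputs differ with probability
at most $3d/(2n)\le3/32$. By (\ref{eq:close}), the event
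\[
 E_i=\Big\{\|h\|\le2\sqrt n,\quad
 \dist\big(g_i,\ \spn(b,\tilde h,A\tilde x_i)\big)\le81\,\varepsilon\sqrt n\Big\}
\]
therefore has probability at least $2/5-1/50-3/32>1/4$. Given $\mathcal F$ and
$h$, the events $E_i$ are independent and equally likely. Jensen's inequality gives
\begin{equation}\label{eq:all}
 \Pr(E_1\cap\dots\cap E_m)\ge4^{-m}.
\end{equation}

\emph{Removing the advice.}
When $\|h\|\le2\sqrt n$, the triple $(w,\tilde q,\tilde h)$ takes at most
\[
 2^B\,(5\sqrt n/\gamma)^{2n}\le2^B\eta^{-8n}
\]
values. Here we used $5n^{5/2}\le n^3\le\eta^{-3}$. Fix one such value. Consider
the procedure that performs the $m$ runs with this value as a constant, and also
multiplies each output by $A$. We analyze it without conditioning on the true value
of the triple.

The procedure makes $N=m(d+1)\le n/4$ adaptive products with $A$. Its auxiliary
randomness consists of the $g_i$ and the noise. By the fact above, all its exact
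products lie in the span of $N$ Gaussian vectors that are independent of the $g_i$.
Adding $b$ and $\tilde h$ gives a subspace $S$ of dimension at most $n/2$, still
independent of the $g_i$.

Put $\kappa=\lceil n/2\rceil$. The Chernoff bound
$\Pr(\chi^2_\kappa\le t)\le(\mathrm{e}t/\kappa)^{\kappa/2}$, valid for $t<\kappa$,
yields
\[
 \Pr\big(\dist(g_i,S)\le81\,\varepsilon\sqrt n\ \text{ for all } i\big)
 \le(200\,\varepsilon)^{\kappa m}\le\varepsilon^{mn/4},
\]
because $200\,\varepsilon\le\sqrt\varepsilon$. If all $E_i$ occur, then this event
occurs for the true value of the triple. A union bound and (\ref{eq:all}) give
\[
 4^{-m}\le2^B\,\eta^{-8n}\,\varepsilon^{mn/4}.
\]
Taking logarithms, and using $m\ge n/(16d)$ and $2m\le n\log(1/\eta)$, completes
the proof.
\end{proof}

\begin{remark}
Replacing advice by simultaneous success on many instances is a known technique for
function inversion \citep[see][]{cglq}. To compare with Theorem \ref{thm:full},
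take $\eta=\varepsilon^\beta$ with $\beta\ge1$, and let the memory hold $s$ vectors
with $\log(1/\varepsilon)$ bits per entry. Theorem \ref{thm:bits} then requires
$d\ge n/(64(s+9\beta))$.
\end{remark}

\end{document}
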